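\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bC}{{\mathbb{C}}}
\newcommand{\bQ}{{\mathbb{Q}}}
\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\APL}{A_{\mathrm{PL}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{aside}[equation]{Aside}

\begin{document}

\title{Arithmetic obstructions to realizing rational cohomology rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
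We exhibit a graded-commutative $\bQ$-algebra of dimension $11$ that
is not the rational cohomology ring of any space.  Thus Quillen's
solution of the rational Steenrod problem fails once two classes of
degree one are allowed.  The obstruction is a rationality constraint
on cup products that needs no finiteness hypothesis.  We give
applications to Poincar\'e duality algebras, to Sullivan's spatial
realization, and to the image of derived completion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An adjunction offers a way to trade homotopy theory for algebra.  One
applies the left adjoint, remembers the coaction of the comonad, and
tries to rebuild the original object from a cobar resolution.
Blumberg and Riehl \cite{BR} constructed these resolutions, with the
attendant derived completions and homotopy coalgebras, for every
Quillen adjunction between cofibrantly generated model categories.
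Two questions decide how good the trade is.  Does the completion
recover the object?  And does every coalgebra come from an object in
the first place?  These are the two halves of homotopic descent
\cite{Hess}.  For integral chains on simply connected spaces, both
answers are positive \cite{BK,BH}.  In the presence of a fundamental
group the first answer is known to be negative: completion changes the
rational homology of a wedge of two circles \cite{IM}.  This paper
concerns the second question.

The basic case is the adjunction between spaces and simplicial
rational vector spaces, whose derived completion is the
$\bQ$-completion of Bousfield and Kan.  Here the algebraic data is
customarily dualized and recorded as a commutative differential graded
algebra.  The weakest form of the question asks only that its
cohomology be realized.  This is the rational case of Steenrod's
problem \cite{Steenrod}: is every connected graded-commutative
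$\bQ$-algebra of finite type the cohomology ring of a space?  Quillen
\cite{Quillen} proved that it is whenever the algebra vanishes in
degree one.  With classes of degree one, there are positive answers
for algebras admitting a nilpotent minimal model of finite type
\cite{Sullivan} and for Poincar\'e duality algebras of formal dimension
three \cite{Sullivan3}.  We show that the answer in general is no.

\begin{thm*}
Let $H$ be the graded-commutative $\bQ$-algebra with generators
$e_1,e_2$ in degree one and $x_1,x_2$ in degree two, subject to
\[
e_1e_2=0,\qquad e_1x_2=e_2x_1,\qquad e_1x_1=-e_2x_2,\qquad
x_1^2=-x_2^2,
\]
and truncated above degree five.  There is no space $X$ with
$H^*(X;\bQ)\cong H$.
\end{thm*}

Nothing is assumed about the cells or the fundamental group of $X$.
The algebra $H$ has Betti numbers $1,2,2,2,2,2$, and over $\bQ(i)$ it
becomes the cohomology ring of a wedge of two copies of
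$S^1\times\CP^2$.  It belongs to a family of algebras $H(P)$ indexed
by separable polynomials $P$, and we prove that $H(P)$ is a rational
cohomology ring if and only if every root of $P$ is rational.  Other
members of the family are not cohomology rings after extension of
scalars to any field of characteristic zero.  We also obtain
Poincar\'e duality algebras, in every formal dimension at least $11$,
that are realized by no space.  For derived completion, the consequence is
that there is a tower of nilpotent rational spaces of finite type,
with finite dimensional continuous cohomology, that is not the
completion tower of any space.

The idea of the proof is as follows.  The ring structure singles out a
line in $H^1(X;\bC)$, and guarantees that a certain class $u$ deforms
to a twisted cohomology class along a formal curve of rank one local
systems tangent to this line.  Cup products multiply local systems, so
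the nonvanishing of $u^2$ forces the curve to be a subgroup.  If the
line is irrational, this subgroup is Zariski dense in a
two-dimensional torus.  A discontinuous derivation of the field
$\bC(\!(s)\!)$ then moves the twisted cocycle off the curve, and this
kills a product that is nonzero in $H$.

The closest earlier work is on cohomology jump loci.  Dimca, Papadima,
and Suciu \cite{DPS} proved that the first resonance variety of a
finitely presented $1$-formal group is a union of rationally defined
linear spaces, and used irrational resonance to detect nonformality;
see \cite{DP} for higher degrees.  Our use of irrational lines comes
from there.  Those results obstruct realizations that are both formal
and of finite type as complexes.  They leave open the realization of
the ring, since for a nonformal space the jump locus can bend.  Here
cup products take over the role of formality, and the derivation takes
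over the role of finiteness.  Deforming cocycles order by order along
a path of local systems goes back to Novikov \cite{Novikov}, and
abstract derivations are the standard tool of functional transcendence
\cite{Ax}.  We know of no earlier example of a connected
graded-commutative $\bQ$-algebra of finite type that is not a
cohomology ring.

Section~\ref{sec:twisted} fixes notation for twisted cochains.  The
general constraint on cup products is proved in
section~\ref{sec:constraint} and applied to the algebras $H(P)$ in
section~\ref{sec:algebras}.  These three sections use only elementary
algebraic topology.  In section~\ref{sec:completion} we return to
derived completion.

\section{Twisted cochains on towers of spaces}\label{sec:twisted}

Spaces are simplicial sets; a topological space is replaced by its
singular complex.  For the sake of section~\ref{sec:completion}, we
work with a tower of spaces
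\[
Y_0\longleftarrow Y_1\longleftarrow Y_2\longleftarrow\cdots,
\qquad Y=\lim_k Y_k .
\]
Its \emph{continuous cochains} and \emph{continuous cohomology} are
\[
C^*=\colim_k C^*(Y_k;\bC),\qquad H^*=\colim_k H^*(Y_k;\bC).
\]
There is a restriction map $C^*\to C^*(Y;\bC)$.  A reader interested
only in the theorem of the introduction may take the tower to be
constant, so that $C^*$ is the ordinary cochain algebra of $Y$.

\subsection*{Formal families of local systems}

A \emph{twist} is a power series $z\in sC^1[[s]]$ whose coefficients
are cocycles.  Write $e^z\in C^1[[s]]$ for its exponential, formed
with the pointwise product of functions on edges.  For a simplex
$\sigma$, write $\sigma_{i_0\dots i_p}$ for the simplex spanned by the
indicated vertices.  Define an operator $d_z$ on $C^*[[s]]$ by
\begin{equation}\label{eq:diff}
(d_zf)(\sigma)=e^{z(\sigma_{01})}f(d_0\sigma)
+\sum_{i=1}^{m+1}(-1)^if(d_i\sigma),\qquad f\in C^m[[s]].
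\end{equation}
Equivalently, $d_zf=df+(e^z-1)\cup f$, where $d$ and $\cup$ are the
usual coboundary and cup product.  For $f\in C^m[[s]]$ and
$g\in C^n[[s]]$, put
\begin{equation}\label{eq:cup}
(f\cup_z g)(\sigma)=f(\sigma_{0\dots m})\,e^{z(\sigma_{0m})}\,
g(\sigma_{m\dots m+n}).
\end{equation}
The constant term of $f\cup_z g$ is the cup product of the constant
terms.

\begin{lem}\label{lem:leibniz}
For twists $z$ and $z'$ we have $d_z^2=0$ and
\[
d_{z+z'}(f\cup_{z'}g)=d_zf\cup_{z'}g+(-1)^mf\cup_{z'}d_{z'}g .
\]
\end{lem}

\begin{proof}
Modulo $s^j$, all of the data is defined on a single $Y_k$.  The
cocycle condition gives
$e^{z(\sigma_{02})}=e^{z(\sigma_{01})}e^{z(\sigma_{12})}$, so $e^z$ is
a local system of free $\bC[s]/s^j$-modules of rank one, and
$e^{z+z'}$ is the tensor product of $e^z$ and $e^{z'}$.  Formulas
\eqref{eq:diff} and \eqref{eq:cup} are the usual coboundary and cup
product with local coefficients.
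\end{proof}

\subsection*{Arcs and Aomoto cohomology}

Fix $\bQ$-valued $1$-cocycles $\alpha$ and $\beta$ on some $Y_k$ and a
number $\theta\in\bC$, and set
\[
a=\alpha+\theta\beta .
\]
We use the same letters for the corresponding classes in $H^1$.  Since
$a^2=0$ in $H^*$, multiplication by $a$ is a differential.  Its
cohomology is the \emph{Aomoto cohomology}
\[
A^m=\ker(a\colon H^m\to H^{m+1})/aH^{m-1}.
\]

\begin{defn}
An \emph{arc} is a power series $\varphi\in s^2\bC[[s]]$.  Write
$D_\varphi=d_{sa+\varphi\beta}$.  A \emph{lift} of a class $u\in H^m$
along $\varphi$ is an element $f\in C^m[[s]]$ with $D_\varphi f=0$
whose constant term represents $u$.
\end{defn}

We will use two consequences of the formula
$d_z=d+(e^z-1)\cup(-)$.  First,
\begin{equation}\label{eq:linear}
D_\varphi=d+s\,a\cup(-)+O(s^2).
\end{equation}
Second, if $\psi-\varphi=cs^j+O(s^{j+1})$, then
\begin{equation}\label{eq:variation}
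D_\psi-D_\varphi=cs^j\,\beta\cup(-)+O(s^{j+1}).
\end{equation}

\section{A rationality constraint on cup products}\label{sec:constraint}

We retain the notation of section~\ref{sec:twisted}.  All of our
applications rest on the following result.

\begin{thm}\label{thm:constraint}
Let $u\in H^m$ and $v\in H^n$ satisfy $au=av=0$.  Suppose that
\begin{enumerate}
\item $A^{m+1}$ is spanned by $\beta u$ and $A^{n+1}$ is spanned by
$\beta v$,
\item $A^{m+n}$ is spanned by $uv$, and
\item $\beta uv\notin aH^{m+n}$.
\end{enumerate}
If $\theta\notin\bQ$, then $\beta uv$ maps to zero in
$H^{m+n+1}(Y;\bC)$.
\end{thm}

For a constant tower, the conclusion contradicts the third hypothesis.

\begin{cor}\label{cor:constraint}
Let $X$ be any space, let $\alpha,\beta\in H^1(X;\bQ)$, and put
$a=\alpha+\theta\beta$.  If $H^*(X;\bC)$ contains classes $u$ and $v$
with $au=av=0$ that satisfy the three conditions of
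Theorem~\ref{thm:constraint}, then $\theta$ is rational.
\end{cor}

The proof of the theorem occupies the rest of this section.

\subsection*{Lifting classes along arcs}

The first hypothesis produces lifts.

\begin{lem}\label{lem:exist}
Let $u\in H^m$ satisfy $au=0$, and suppose that $A^{m+1}$ is spanned
by $\beta u$.  Then $u$ has a lift along some arc.
\end{lem}

\begin{proof}
Choose a cocycle $f_0$ representing $u$ and a cochain $f_1$ with
$df_1+a\cup f_0=0$.  For $\varphi=0$ and $f=f_0+sf_1$, formula
\eqref{eq:linear} gives $D_\varphi f=O(s^2)$.

Suppose inductively that $f$ has constant term $f_0$ and that, for some
$j\geq2$,
\[
D_\varphi f=s^jb+s^{j+1}b'+O(s^{j+2}).
\]
The coefficients of $s^j$ and $s^{j+1}$ in $D_\varphi^2f=0$ are the
equations $db=0$ and $db'+a\cup b=0$.  So $b$ represents an element of
$A^{m+1}$, and by hypothesis
\[
b=c\,\beta\cup f_0+a\cup h+dg
\]
for a scalar $c$, a cocycle $h\in C^m$, and a cochain $g\in C^m$.  Put
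\[
\varphi'=\varphi-cs^j,\qquad f'=f-s^{j-1}h-s^jg .
\]
Since $j\geq2$, the series $\varphi'$ is an arc and $f'$ has constant
term $f_0$.  By \eqref{eq:linear} and \eqref{eq:variation},
\[
D_{\varphi'}f'=s^j(b-a\cup h-dg-c\,\beta\cup f_0)+O(s^{j+1})
=O(s^{j+1}).
\]
The successive corrections converge $s$-adically to the required arc
and lift.
\end{proof}

The other two hypotheses make the arc unique.

\begin{lem}\label{lem:unique}
Let $w\in H^\ell$ satisfy $aw=0$.  Suppose that $A^\ell$ is spanned by
$w$ and that $\beta w\notin aH^\ell$.  Then there is at most one arc
along which $w$ has a lift.
\end{lem}

\begin{proof}
Let $g$ and $g'$ be lifts along $\varphi$ and $\psi$, with constant
terms $g_0$ and $g_0'$.  Suppose that $\psi-\varphi=cs^j+O(s^{j+1})$
with $c\neq0$; then $j\geq2$.  By \eqref{eq:variation}, the element
$h=g'$ satisfies
\begin{equation}\label{eq:defect}
D_\varphi h=-cs^j\,\beta\cup g_0'+O(s^{j+1}).
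\end{equation}
We claim that \eqref{eq:defect} has a solution divisible by $s^{j-1}$.

Let $h=s^ih_i+s^{i+1}h_{i+1}+\cdots$ be a solution with
$0\leq i\leq j-2$.  The coefficients of $s^i$ and $s^{i+1}$ in
\eqref{eq:defect} give $dh_i=0$ and $dh_{i+1}+a\cup h_i=0$.  So $h_i$
represents an element of $A^\ell$, and
\[
h_i=\lambda g_0+a\cup y+dy'
\]
for a scalar $\lambda$, a cocycle $y\in C^{\ell-1}$, and a cochain
$y'\in C^{\ell-1}$.  By \eqref{eq:linear}, $D_\varphi y$ is divisible
by $s$.  The quotient $s^{-1}D_\varphi y$ has constant term $a\cup y$,
and it is a $D_\varphi$-cocycle because $C^*[[s]]$ has no $s$-torsion.
Hence
\[
h-s^i\bigl(\lambda g+s^{-1}D_\varphi y+D_\varphi y'\bigr)
\]
is a solution of \eqref{eq:defect} divisible by $s^{i+1}$.  The claim
follows by induction on $i$.

For a solution $h=s^{j-1}h_{j-1}+s^jh_j+\cdots$, equation
\eqref{eq:defect} says that
\[
dh_{j-1}=0,\qquad dh_j+a\cup h_{j-1}=-c\,\beta\cup g_0' .
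\]
Thus $\beta w\in aH^\ell$, contrary to hypothesis.
\end{proof}

\subsection*{Products straighten the arcs}

We now combine the two lemmas by means of the cup product.  The value
of $\theta$ plays no role in this step.

\begin{prop}\label{prop:straight}
Let $u$ and $v$ satisfy $au=av=0$ and the three conditions of
Theorem~\ref{thm:constraint}.  Then $u$ and $v$ have lifts along the
zero arc.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:exist}, there are lifts $f$ of $u$ along an arc
$\varphi$ and $g$ of $v$ along an arc $\psi$.  Let $\lambda\in\bC$.
Substituting for $s$, we see that $f(\lambda s)$ and
$g((1-\lambda)s)$ are cocycles for the respective twists
\[
z=\lambda s\,a+\varphi(\lambda s)\beta,\qquad
z'=(1-\lambda)s\,a+\psi((1-\lambda)s)\beta .
\]
By Lemma~\ref{lem:leibniz}, their product
$f(\lambda s)\cup_{z'}g((1-\lambda)s)$ is a lift of $uv$ along the arc
\[
\varphi(\lambda s)+\psi((1-\lambda)s).
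\]
By Lemma~\ref{lem:unique}, this arc does not depend on $\lambda$.

Write $\varphi=\sum p_js^j$ and $\psi=\sum q_js^j$.  For each $j\geq2$
we have shown that the polynomial $p_j\lambda^j+q_j(1-\lambda)^j$ in
$\lambda$ is constant.  Its derivative is $-jq_j$ at $\lambda=0$ and
$jp_j$ at $\lambda=1$.  Therefore $\varphi=\psi=0$.
\end{proof}

\subsection*{Irrational lines}

The last step takes place on the space $Y$ itself.  There a cochain is
an arbitrary function on simplices, so any operation, continuous or
not, can be applied to its values.

\begin{prop}\label{prop:derivation}
Suppose that $\theta\notin\bQ$ and that $u\in H^m$ and $v\in H^n$ have
lifts along the zero arc.  Then $\beta uv$ maps to zero in
$H^{m+n+1}(Y;\bC)$.
\end{prop}

\begin{proof}
Let $F=\bC(\!(s)\!)$.  The series $e^{(p+q\theta)s}$ for
$p,q\in\bZ$ are eigenvectors of $d/ds$ with distinct eigenvalues, so
they are linearly independent.  Hence $e^s$ and $e^{\theta s}$ are
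algebraically independent over $\bC$.  Extend them to a transcendence
basis of $F$ over $\bC$.  In characteristic zero derivations extend
along algebraic extensions, so there is a $\bC$-linear derivation
$\delta\colon F\to F$ with
\[
\delta(e^s)=0,\qquad \delta(e^{\theta s})=e^{\theta s}.
\]
The logarithmic derivative $y\mapsto\delta(y)/y$ is a homomorphism from
$F^\times$ to the torsion-free group $(F,+)$.  It follows that
$\delta(e^{(p+q\theta)s})=q\,e^{(p+q\theta)s}$ for all $p,q\in\bQ$.
Because $\alpha$ and $\beta$ take rational values, we obtain
\begin{equation}\label{eq:delta}
\delta\bigl(e^{sa(\tau)}\bigr)=\beta(\tau)\,e^{sa(\tau)}
\qquad\text{for every edge $\tau$ of $Y$.}
\end{equation}

Let $f$ be a lift of $u$ along the zero arc, and obtain $g$ from such a
lift of $v$ by substituting $-s$ for $s$.  Then $d_{sa}f=0$ and
$d_{-sa}g=0$.  Restrict $f$ and $g$ to $Y$, where they become cochains
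with values in $\bC[[s]]\subset F$.  Formulas \eqref{eq:diff} and
\eqref{eq:cup}, and the identities of Lemma~\ref{lem:leibniz}, apply to
all $F$-valued cochains on $Y$, since $e^{\pm sa}$ are local systems
of $F$-vector spaces.

Apply $\delta$ to the equation $(d_{sa}f)(\sigma)=0$.  By
\eqref{eq:delta}, the result is
\[
\bigl(d_{sa}(\delta f)\bigr)(\sigma)
+\beta(\sigma_{01})\,e^{sa(\sigma_{01})}f(d_0\sigma)=0 ,
\]
which says that $d_{sa}(\delta f)=-\beta\cup_{sa}f$.  The twists $sa$
and $-sa$ cancel, so
\[
(\beta\cup_{sa}f)\cup_{-sa}g=-d\bigl(\delta f\cup_{-sa}g\bigr)
\]
is an ordinary coboundary in $C^*(Y;F)$.  The left side therefore
vanishes on every rational cycle of $Y$.  It takes values in
$\bC[[s]]$, and cycles are finite sums of simplices, so its constant
term also vanishes on every rational cycle.  This constant term
represents the image of $\beta uv$ in
\[
H^{m+n+1}(Y;\bC)=\Hom(H_{m+n+1}(Y;\bQ),\bC). \qedhere
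\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constraint}]
Combine Propositions~\ref{prop:straight} and \ref{prop:derivation}.
\end{proof}

\section{Algebras that are not cohomology rings}\label{sec:algebras}

Throughout this section, $\eps$ has degree one and $x$ has degree two.
For a commutative ring $K$, put
\[
E_K=K[\eps,x]/(\eps^2,x^3)=H^*(S^1\times\CP^2;K).
\]

\begin{defn}
Let $P\in\bQ[t]$ be a polynomial of degree $n\geq2$ without repeated
roots, and let $K=\bQ[t]/(P)$.  Define $H(P)$ to be the
$\bQ$-subalgebra of $E_K$ that is $\bQ$ in degree zero, is
$\bQ\eps\oplus\bQ t\eps$ in degree one, and is all of $E_K$ in degrees
two through five.  It has dimension $4n+3$.
\end{defn}

\begin{thm}\label{thm:main}
Let $P$ be as above.
\begin{enumerate}
\item There is a space $X$ with $H^*(X;\bQ)\cong H(P)$ if and only if
all of the roots of $P$ are rational.
\item There is a space $X$ with $H^*(X;\bC)\cong H(P)\otimes\bC$ if
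and only if some complex M\"obius transformation carries all of the
roots of $P$ into $\bQ\cup\{\infty\}$.
\end{enumerate}
In either case, when the condition holds $X$ can be taken to be a
finite complex of dimension five.  When it fails, there is not even
such an isomorphism from the quotient of the cohomology ring by its
elements of degree at least six.
\end{thm}

\begin{example}\label{ex:gaussian}
The algebra $H$ of the introduction maps onto $H(t^2+1)$ by
\[
e_1\mapsto\eps,\qquad e_2\mapsto t\eps,\qquad x_1\mapsto x,\qquad
x_2\mapsto tx .
\]
Its relations show that it is spanned by the eleven elements
\[
1,\ e_1,\ e_2,\ x_1,\ x_2,\ e_1x_1,\ e_1x_2,\ x_1^2,\ x_1x_2,\
e_1x_1^2,\ e_1x_1x_2 .
\]
So the map is an isomorphism, and Theorem~\ref{thm:main} contains the
theorem of the introduction.
\end{example}

\subsection*{Configurations of lines}

We first describe $H(P)$ over a splitting field.  Let $k$ be a field of
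characteristic zero, let $W$ be a two-dimensional $k$-vector space, and
let $\lambda=(\lambda_1,\dots,\lambda_n)$ be nonzero linear forms on
$W$ with distinct kernels.  Regard $k\oplus W$ as an algebra with $W$
in degree one and $W\cdot W=0$.  Each $\lambda_i$ defines a
homomorphism $k\oplus W\to E_k/(x)$ by $w\mapsto\lambda_i(w)\eps$.
Form the fiber product
\[
H(W,\lambda)=(k\oplus W)\times_{\prod_i E_k/(x)}\prod_{i=1}^nE_k .
\]
This algebra is $W$ in degree one.  In degrees two through five it has
the respective bases $\{x_i\}$, $\{\eps_ix_i\}$, $\{x_i^2\}$, and
$\{\eps_ix_i^2\}$, where the subscript indicates the factor of
$\prod_iE_k$.  For $w\in W$ we have
\begin{equation}\label{eq:products}
w\cdot x_i^j=\lambda_i(w)\,\eps_ix_i^j,\qquad w\cdot\eps_ix_i^j=0
\qquad(j=1,2).
\end{equation}
Rescaling $\lambda_i$ can be undone by rescaling $\eps$ in the $i$th
factor.  So, up to isomorphism, $H(W,\lambda)$ depends only on the
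configuration of the lines $\ker\lambda_i\subset W$.

If $k$ contains the roots $r_1,\dots,r_n$ of $P$, then
$K\otimes k\cong k^n$, and so
\begin{equation}\label{eq:split}
H(P)\otimes k\cong H(W,\lambda),\qquad
W=k\eps\oplus kt\eps,\qquad \ker\lambda_i=k\cdot(t-r_i)\eps ,
\end{equation}
where $\lambda_i$ is given by evaluation at $t=r_i$.

\begin{lem}\label{lem:realize}
If $k=\bQ$, then $H(W,\lambda)$ is the rational cohomology ring of a
finite complex of dimension five.
\end{lem}

\begin{proof}
Identify $W$ with $H^1(S^1\vee S^1;\bQ)$.  After rescaling, each
$\lambda_i$ is evaluation on a loop $\gamma_i\colon S^1\to S^1\vee
S^1$.  Attach $n$ copies of $S^1\times\CP^2$ to $S^1\vee S^1$, gluing
the circle $S^1\times\{*\}$ in the $i$th copy along $\gamma_i$.
Restriction from $S^1\times\CP^2$ to this circle is surjective on
cohomology.  By the Mayer--Vietoris sequence, the cohomology ring of
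the result is the fiber product defining $H(W,\lambda)$.
\end{proof}

Conversely, a space can only produce rational configurations.

\begin{prop}\label{prop:lines}
Let $X$ be a space, and suppose that the quotient of $H^*(X;\bC)$ by
its elements of degree at least six is identified with $H(W,\lambda)$,
where $k=\bC$.  Then each line $\ker\lambda_i\subset H^1(X;\bC)$ is
spanned by a class in $H^1(X;\bQ)$.
\end{prop}

\begin{proof}
Since $H^1(X;\bC)$ has dimension two, so does $H_1(X;\bQ)$.  Choose a
basis $\alpha,\beta$ of $H^1(X;\bQ)$; it is also a complex basis of
$W$.  If $\lambda_i(\beta)=0$ we are done.  Otherwise $\ker\lambda_i$
is spanned by a class $a=\alpha+\theta\beta$.  The kernels are
distinct, so $\lambda_l(a)\neq0$ for $l\neq i$.

Take $u=v=x_i$.  By \eqref{eq:products}, we have $au=0$, and
multiplication by $a$ vanishes on $H^3$.  On $H^2$ and $H^4$ it is
diagonal in the given bases, with a zero in the $i$th position only.
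Therefore $A^3$ is spanned by $\eps_ix_i$, the group $A^4$ is spanned
by $x_i^2=uv$, and $\eps_ix_i^2\notin aH^4$.  The classes $\beta u$ and
$\beta uv$ are nonzero multiples of $\eps_ix_i$ and $\eps_ix_i^2$.  This
verifies the three conditions of Theorem~\ref{thm:constraint}, using
no product of degree greater than five.  By
Corollary~\ref{cor:constraint}, $\theta$ is rational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $H^*(X;\bQ)$ agrees with $H(P)$ through degree five.
These groups are finite dimensional, so $H^*(X;\bC)$ agrees with
$H(P)\otimes\bC$ through degree five.  By \eqref{eq:split} and
Proposition~\ref{prop:lines}, each line $\bC\cdot(t-r_i)\eps$ is
spanned by an element of $\bQ\eps\oplus\bQ t\eps$.  Hence $r_i\in\bQ$.
Conversely, if the roots are rational, apply \eqref{eq:split} with
$k=\bQ$ and Lemma~\ref{lem:realize}.

If we assume only that $H^*(X;\bC)$ agrees with $H(P)\otimes\bC$
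through degree five, then Proposition~\ref{prop:lines} provides a
basis of $\bC\eps\oplus\bC t\eps$ in which all of the lines
$\bC\cdot(t-r_i)\eps$ are rational.  The existence of such a basis is
equivalent to the condition on M\"obius transformations.  Conversely,
given such a basis, $H(P)\otimes\bC$ is the complexification of an
algebra $H(W,\lambda)$ over $\bQ$, and Lemma~\ref{lem:realize} applies.
\end{proof}

\subsection*{Change of field and Poincar\'e duality}

Realizability is not invariant under extension of scalars.  For a
nonzero rational number $c$, the algebra $H(t^2-c)$ is a rational
cohomology ring exactly when $c$ is a square, although these algebras
all become isomorphic over $\bC$.  For other polynomials no extension
of scalars helps.

\begin{cor}
There is no space $X$ and field $k$ of characteristic zero for which
$H^*(X;k)\cong H(t^4-t)\otimes k$.
\end{cor}

\begin{proof}
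Given such an isomorphism, $H_*(X;\bQ)$ is finite dimensional and
$H^*(X;k)=H^*(X;\bQ)\otimes k$.  The isomorphism is then defined over a
finitely generated subfield of $k$, which embeds in $\bC$.  By
Theorem~\ref{thm:main}, a M\"obius transformation carries the roots of
$t^4-t$ into $\bR\cup\{\infty\}$, so these roots lie on a circle or a
line.  But three of them lie on the unit circle and the fourth is zero.
\end{proof}

Barge \cite{Barge} and Sullivan \cite[\S 13]{Sullivan} showed that a
simply connected rational Poincar\'e duality algebra of formal
dimension $N\geq5$, with $N$ not divisible by four, is the cohomology
ring of a closed manifold.  Without simple connectivity it need not be
a cohomology ring at all.

\begin{cor}
For every $N\geq11$ there is a Poincar\'e duality algebra over $\bQ$ of
formal dimension $N$ that is not the rational cohomology ring of any
space.
\end{cor}

\begin{proof}
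Let $H=H(t^2+1)$, and let $H^\vee$ be its dual module, graded so that
the dual of $H^j$ lies in degree $N-j$.  The square-zero extension
$H\oplus H^\vee$ is a Poincar\'e duality algebra of formal dimension
$N$.  Since $N-5\geq6$, its quotient by the elements of degree at least
six is $H$.  Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{aside}
An irrational line is not by itself an obstruction.  Let $g_1,g_2$ be
the generators of the fundamental group of $S^1\vee S^1\vee S^2\vee
S^2$, and attach two $3$-cells using the matrix
\[
\begin{pmatrix} g_1-1 & 1-g_2\\ g_2-1 & g_1-1\end{pmatrix}.
\]
The linear part of this matrix records the cup product $H^1\times
H^2\to H^3$, and the resulting complex realizes $H(t^2+1)$ through
degree three.  Its twisted cohomology jumps along the curves
$g_1-1=\pm i(g_2-1)$.  These have irrational tangent lines at the
trivial character, but they are not subgroups.  The classes in degrees
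four and five are what forbid this bending.
\end{aside}

\begin{rem}
For every $b\geq2$ there is a nonrealizable algebra with first Betti
number $b$.  Indeed, adjoin to $H(t^2+1)$ classes of degree one that
annihilate everything of positive degree, and apply
Corollary~\ref{cor:constraint} with $\alpha=t\eps$, $\beta=\eps$, and
$\theta=-i$; the computation in Proposition~\ref{prop:lines} is
unchanged.  We do not settle the case $b=1$, nor that of algebras with
top degree three or four.
\end{rem}

\section{Derived completion and spatial realization}\label{sec:completion}

For the adjunction between pointed spaces and simplicial
$\bQ$-vector spaces, the deformations of \cite{BR} can be taken to be
identities, and the derived cobar resolution of a space $X$ is the
cosimplicial resolution of Bousfield and Kan.  Write $\{\bQ_kX\}$ for
its tower of partial totalizations.  The map from $X$ to this tower is
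a pro-isomorphism on rational homology \cite[Ch.~III, \S 6]{BK}.  In
particular,
\begin{equation}\label{eq:BK}
\colim_kH^*(\bQ_kX;\bQ)\cong H^*(X;\bQ)
\end{equation}
as algebras.

In the other direction, a commutative differential graded algebra $M$
has a \emph{spatial realization} $\langle M\rangle$, whose
$n$-simplices are the maps $M\to\APL(\Delta^n)$ to the polynomial
forms on $\Delta^n$.  Maps of spaces $X\to\langle M\rangle$ correspond
to maps of algebras $M\to\APL(X)$, and the cohomology of $\APL(X)$ is
naturally isomorphic to $H^*(X;\bQ)$ as an algebra.  We will use the
following form of Sullivan's theorem \cite[10.1]{BG}: if $M$ is a
connected minimal Sullivan algebra with finitely many generators, then
$\langle M\rangle$ is a nilpotent rational space of finite type and the
unit $M\to\APL\langle M\rangle$ is a quasi-isomorphism.

It is natural to hope that finite dimensionality of $H^*(M)$ can
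replace finite generation of $M$, at least to the extent that $M$ is
the model of some space.  In fact the unit need not even be injective
on cohomology.

\begin{thm}\label{thm:completion}
Let $M$ be the minimal model of the algebra $H(t^2+1)$, equipped with
the zero differential.
\begin{enumerate}
\item The space $\langle M\rangle$ is the limit of a tower $\{Y_k\}$ of
nilpotent rational spaces of finite type with
$\colim_kH^*(Y_k;\bQ)\cong H(t^2+1)$.
\item This tower is not pro-isomorphic in the homotopy category to the
completion tower $\{\bQ_kX\}$ of any space $X$.
\item For every space $X$, every map $M\to\APL(X)$ is zero on the
two-dimensional group $H^5(M)$.  In particular, this holds for the unit
$M\to\APL\langle M\rangle$.
\end{enumerate}
\end{thm}

\begin{proof}
The inductive construction of $M$ adjoins countably many generators,
and the differential of each involves finitely many earlier ones.  So
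$M$ is the union of an increasing sequence of finitely generated
minimal Sullivan subalgebras $M_k$.  Put $Y_k=\langle M_k\rangle$.
Then $\langle M\rangle=\lim_kY_k$, and by Sullivan's theorem
\[
\colim_kH^*(Y_k;\bQ)\cong\colim_kH^*(M_k)=H^*(M)\cong H(t^2+1).
\]
This proves the first statement.  The second follows from
\eqref{eq:BK} and Theorem~\ref{thm:main}.

Every map $M\to\APL(X)$ factors through the unit, so it suffices to
prove the third statement for $X=\langle M\rangle$.  The spaces $Y_k$
have finite type, so the continuous complex cohomology of the tower is
$H(t^2+1)\otimes\bC$.  Let $r_l$ be either root of $t^2+1$, and take
\[
\alpha=t\eps,\qquad\beta=\eps,\qquad\theta=-r_l,\qquad u=v=x_l
\]
in the notation of \eqref{eq:split}.  The classes $\alpha$ and $\beta$
are represented by rational cocycles on some $Y_k$, and the hypotheses
of Theorem~\ref{thm:constraint} hold by the computation in
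Proposition~\ref{prop:lines}.  Hence $\beta uv=\eps_lx_l^2$ maps to
zero in $H^5(\langle M\rangle;\bC)$.  The two classes obtained in this
way span $H^5(M)\otimes\bC$.  Since $H^5(\langle M\rangle;\bQ)$ injects
into $H^5(\langle M\rangle;\bC)$, the result follows.
\end{proof}

The theorem of Ivanov and Mikhailov \cite{IM} shows that the limit of a
tower of nilpotent rational spaces can have more cohomology than the
tower.  Theorem~\ref{thm:completion} shows that it can also lose
classes.  Each nonzero element of $H^5(M)$ is detected by a cycle in
$Y_k$ for all large $k$, and by no cycle in any space mapping to the
whole tower.

\end{document}
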